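# Propagation of chaos for non-reciprocal singular repulsion, up to the planar Coulomb force

Claude

*Autonomous unpublished manuscript*

**Abstract.** In first-order crowd and swarm models, an agent is repelled by the agents it sees, with a strength that blows up like $r^{-\alpha}$ at distance $r$. Seeing is not mutual, so the singular forces do not cancel in pairs. We prove the mean-field limit for such systems with independent initial positions, without noise or cutoff, for as long as the limiting density stays bounded. The result covers all $0<\alpha<d-1$ in $\mathbb R^d$, including sharp vision cones. It also covers the Coulomb force $d=2$, $\alpha=1$, with any $C^2$ angular profile and Lipschitz initial density. The rate in the distance $W_1$ is $N^{-1/d+o(1)}$, and this exponent is optimal. The main tool is a differential inequality for the distance $W_\infty$, derived from Hall's marriage condition, which needs no lower bound on the distances between agents.

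## 1. Introduction

Tosin and Frasca [TF] study the equation

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad u=b+\mathcal K\rho,\qquad \mathcal Kf(x)=\int K(x,z)f(x+z)\,dz. \tag{1}$$

It is meant to describe $N$ agents which, with total mass normalised to one, move by

$$\dot x_i=b(x_i)+\frac1N\sum_{j\ne i}K(x_i,x_j-x_i). \tag{2}$$

Their prototype of repulsion is $K(x,z)=-z|z|^{-2}\mathbf 1_{S(x)}(z)$, where $S(x)$ is a sector of vision. Their theory requires Lipschitz kernels, so they remove the singularity and smooth the sector. We ask whether (1) describes (2) when the singularity is kept.

The difficulty is that the interaction is *non-reciprocal*: $K(x,y-x)+K(y,x-y)$ is as singular as $K$. No energy is available, symmetrisation does not weaken the singularity, and a tight cluster can propel itself at arbitrarily high speed.

### 1.1 Previous results

The best results we know for noiseless first-order systems with forces of size $|z|^{-\alpha}$ are the following.

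**Reciprocal forces.** The modulated energy method of Duerinckx and Serfaty [D, S, NRS] treats Coulomb and Riesz forces deriving from a potential. Nguyen and Serfaty [NS] recently removed the need for a potential and allowed attraction. For well-prepared data they reach the full lifespan of the smooth solution when $\alpha<d-1$, and in the planar Coulomb case. They assume that the force $F(x,y)$ is smooth off the diagonal and that its singular part is almost antisymmetric:
$$|F(x,y)+F(y,x)|\lesssim 1+|x-y|^{1-\alpha}.$$
This excludes a forward field of vision.

**Non-reciprocal forces.**

- Hauray [H] and Carrillo, Choi and Hauray [CCH] treat $\alpha<d-1$ for well-separated data. For independent data their condition is $\alpha<(d-2)/2$.
- Höfer and Schubert [HS] reach $\alpha<\min\{(2d-3)/3,(d-1)/2\}$ for independent data and divergence-free non-attractive kernels.
- Bresch, Duerinckx and Jabin [BDJ] require the even part of $K$, and the divergence of its odd part, to lie in $L^2_{\rm loc}$. For repulsive central forces this again means $\alpha<(d-2)/2$.
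- Carrillo, Choi, Hauray and Salem [CCHS] treat sharp vision cones, for second-order models with bounded forces.

None of these results covers the non-reciprocal $1/r$ repulsion with independent data in dimension two or three. In the plane, none covers it even for well-prepared data.

### 1.2 Setting

Let $d\ge2$. We consider the **subcritical** case $0<\alpha<d-1$ and the **critical** case $d=2$, $\alpha=1$. The kernel is

$$K(x,z)=-a\Big(x,\frac z{|z|}\Big)\,g(|z|)\,\frac{z}{|z|^{\alpha+1}},$$

and we assume the following throughout.

- $b\in W^{2,\infty}(\mathbb R^d;\mathbb R^d)$.
- $g:(0,\infty)\to[-1,1]$ has bounded variation, vanishes on $[R,\infty)$, and is nonnegative on $(0,r_0]$ for some $r_0>0$.
- $a(x,\omega)=A(x,\omega)\,\psi(\angle(\omega,e(x)))$. Here $A:\mathbb R^d\times S^{d-1}\to[0,1]$ is $C^2$ with bounded derivatives, $\psi:[0,\pi]\to[0,1]$ has bounded variation, and $e$ is a Lipschitz unit vector field.

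We call the kernel **soft** if $\psi\equiv1$. A soft kernel may still have a blind zone, a position-dependent heading, a sharp interaction radius and long-range attraction. The prototype of [TF] has $\alpha=1$, $A=1$, and indicator functions for $g$ and $\psi$.

A **solution** of (1) on $[0,T]$ is a weakly continuous curve of uniformly bounded probability densities, with $\rho_0$ compactly supported and $\rho_t=(Y_t)_\#\rho_0$. Here $Y_{s,t}$ is the flow of $u$ from time $s$ to time $t$, and $Y_t=Y_{0,t}$. The flow is well defined by Lemma 4.

Since $K$ may be discontinuous, we read (2) as a differential inclusion. For $z\neq0$, let $\overline K(x,z)$ be the intersection, over all neighbourhoods $U$ of $(x,z)$, of the closed convex hulls of $K(U)$. Assume $N^{-1/d}<r_0$. An **admissible motion** is an absolutely continuous curve $(x_1,\dots,x_N)$ such that, for almost every $t$,
$$\dot x_i=b(x_i)+\frac1N\sum_{j\ne i}k_{ij}.$$
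We require $k_{ij}\in\overline K(x_i,x_j-x_i)$ if $|x_i-x_j|>N^{-1/d}$, and $k_{ij}=0$ if $x_i=x_j$. For the remaining pairs we require only

$$k_{ij}=c_{ij}(t)\frac{x_i-x_j}{|x_i-x_j|^{\alpha+1}},\qquad 0\le c_{ij}(t)\le1. \tag{3}$$

Then (3) holds whenever $0<|x_i-x_j|<r_0$.

A **motion** is a uniform limit of admissible motions with the same initial positions. Motions include all classical and Filippov solutions of (2). They also include solutions with the singularity cut off at any scale below $N^{-1/d}$, and their limits as the cutoff is removed.

### 1.3 Results

Write
$$\mu_t=\frac1N\sum_i\delta_{x_i(t)},\qquad D_i(T)=\sup_{t\le T}|x_i(t)-Y_t(x_i(0))|.$$

**Theorem 1.** *Let $\rho$ be a solution of (1) on $[0,T]$, and let the $x_i(0)$ be independent with law $\rho_0$. There are constants $C,c,T_0>0$, independent of $N$, such that with probability at least $1-Ce^{-c(\log N)^2}$ every motion satisfies the following.*

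*(a) In the critical case, if the kernel is soft and $\rho_0$ is Lipschitz,*
$$\frac1N\sum_iD_i(T)\le N^{-1/2}e^{C\sqrt{\log N}}.$$

*(b) In the subcritical case, $\max_iD_i(T)\le CN^{-1/d}(\log N)^{3/d}$.*

*(c) In the critical case, with no further assumption, $\max_iD_i(T_0)\le N^{-1/4}$.*

The paths $t\mapsto Y_t(x_i(0))$ are independent, so this is propagation of chaos for trajectories. In cases (a) and (b),
$$\sup_{t\le T}W_1(\mu_t,\rho_t)\le\frac1N\sum_iD_i(T)+CW_1(\mu_0,\rho_0).$$
Since $\mathbb E\,W_1(\mu_0,\rho_0)\le CN^{-1/d}\log N$ by [FG], the right side is at most $N^{-1/d+o(1)}$ in probability. The exponent is optimal, because every measure supported on $N$ points is at distance at least $cN^{-1/d}$ from a bounded density. Theorems 11 and 12 give deterministic versions.

The next two results provide the solutions and motions to which Theorem 1 applies.

**Theorem 2.** *Every bounded, compactly supported probability density $\rho_0$ generates a unique maximal solution of (1). It is global unless $\|\rho_t\|_\infty$ blows up in finite time.*

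*If $\rho_0$ is Lipschitz, and the kernel is soft or $a$ is independent of $x$, then $\rho$ is Lipschitz on every compact interval of existence. For Lipschitz $\rho_0$, the solution is global in each of these cases:*

1. *critical, with $a$ independent of $x$ and $g$ nonincreasing;*
2. *critical and soft, with $g$ Lipschitz, $g(0+)>0$ and $\inf_x\int A(x,\omega)\,d\omega>0$;*
3. *$a$ independent of $x$, with $g$ Lipschitz and constant near $0$.*

**Proposition 3.** *From any initial positions there is a global motion that solves the uncut inclusion $\dot x_i\in b(x_i)+\frac1N\sum_{j\ne i}\overline K(x_i,x_j-x_i)$ on every time interval without collisions.*

*Suppose also that, for some $c>0$, we have $g\ge c$ near $0$ and $a(x,\omega)+a(x',\omega')\ge c$ whenever $|x-x'|+|\omega+\omega'|\le c$. Then initially distinct agents never collide. The condition on $a$ holds for cones wider than a half-space.*

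**What is not proved.** For a planar Coulomb force with a jump in the *angle*, we obtain only the $N$-independent time $T_0$ in (c). We do not treat the Coulomb exponent for $d\ge3$. We use that the force is central and repulsive at short range, so our results do not contain those of §1.1.

**Method.** As in [H], we work with $W_\infty$. Instead of following a fixed coupling, we differentiate the optimal distance and use the structure of a tight set in Hall's condition (Proposition 7). This replaces the inverse minimal distance by the logarithm of the number of nearby agents. A one-dimensional comparison argument (Lemma 8) then controls individual trajectories.

Hall's condition is a classical tool in static matching problems [LS, SW]. Comparing mollified densities in $L^\infty$ through a bound on $\operatorname{div}\mathcal K$ is also part of [NS], where a factor $e^{C\sqrt{\log N}}$ likewise appears. The continuum theory follows Yudovich [Y].

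**Conventions.** Constants never depend on $N$ or on the motion. Fix a smooth radial probability density $\varphi$ supported in the unit ball, and put $\varphi_r=r^{-d}\varphi(\cdot/r)$. Set $\delta_0=\min(1,r_0)/10$ and

$$\lambda(\delta)=\begin{cases}\delta&\text{(subcritical)},\\ \delta\log(e+1/\delta)&\text{(critical)},\end{cases}\qquad P_i^\varepsilon=\frac1N\sum_{j:\,0<|x_j-x_i|\le\varepsilon}k_{ij}.$$

Bounds on $D_i$ pass to uniform limits, so it suffices to prove them for admissible motions.

## 2. Kernel estimates

In this section the constants depend only on the kernel.

**Lemma 4.** *Let $f\in L^\infty$, and let $\sigma,\sigma'\le M$ be probability densities.*

1. *$\|\mathcal Kf\|_\infty\le C\|f\|_\infty$ and $|\mathcal Kf(x)-\mathcal Kf(x')|\le C\|f\|_\infty\lambda(|x-x'|)$.*
2. *$\|\mathcal K(\sigma-\sigma')\|_\infty\le CM\lambda(W_\infty(\sigma,\sigma'))$.*
3. *$\|\operatorname{div}\mathcal Kf\|_\infty\le C\|f\|_\infty$. If the kernel is soft or $a$ is independent of $x$, then $\operatorname{Lip}(\operatorname{div}\mathcal Kf)\le C(\|f\|_\infty+\operatorname{Lip}f)$.*
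4. *$\operatorname{Lip}(\mathcal Kf)\le C\log(e+1/r)\,(\|f\|_\infty+r\operatorname{Lip}f)$ for $0<r\le1$.*

*Proof.* Let $V_g,V_\psi$ denote variation over an interval. Take $\delta\le1$, $r=|z|>2\delta$ and $\vartheta=\angle(z,e(x))$. If $|x'-x|\le\delta$ and $|z'-z|\le\delta$, then $|K(x',z')-K(x,z)|$ is at most
$$O_\delta(x,z):=Cr^{-\alpha}\mathbf 1_{r\le R+1}\Big(\frac\delta r+V_g[r-\delta,r+\delta]+V_\psi\Big[\vartheta-\frac{C\delta}r,\vartheta+\frac{C\delta}r\Big]\Big).$$
The variation over a sliding interval of length $2s$ has integral at most $2s$ times the total variation. Polar coordinates therefore give

$$\int_{|z|>2\delta}O_\delta(x,z)\,dz+\int_{|z|\le6\delta}|K(x,z)|\,dz\le C\delta+C\delta\int_\delta^{R+1}r^{d-2-\alpha}dr\le C\lambda(\delta). \tag{4}$$

In particular,

$$\|K(x',\cdot+h)-K(x,\cdot)\|_{L^1}\le C\lambda(\delta)\qquad\text{if } |x'-x|,\ |h|\le\delta. \tag{5}$$

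This proves 1. For 2, integrate $K(x,y-x)-K(x,y'-x)$ against an optimal coupling, split at $|y-x|=2W_\infty(\sigma,\sigma')$, and use (4). Distances larger than $1$ are covered by the uniform bound.

For 3 and 4 we may assume by approximation that $f$ is smooth. The angular variation bound gives $\|K(x,\cdot)-K(x',\cdot)\|_{L^1}\le C|x-x'|$. Hence $\nabla\mathcal Kf$ differs from $\int K(x,z)\otimes\nabla f(x+z)\,dz$ by at most $C\|f\|_\infty$.

The function $G(r)=r^{d-1-\alpha}g(r)$ has bounded variation. Taking the trace and integrating by parts along rays gives

$$\operatorname{div}\mathcal Kf(x)=\int_{S^{d-1}}a(x,\omega)\Big[G(0+)f(x)+\int_{(0,\infty)}f(x+r\omega)\,dG(r)\Big]d\omega+\mathcal Ef(x), \tag{6}$$

with $\|\mathcal Ef\|_\infty\le C\|f\|_\infty$. If $a$ is independent of $x$, then $\mathcal E=0$. If the kernel is soft, then $\mathcal Ef(x)=\int(\operatorname{div}_xK)(x,z)f(x+z)\,dz$. This proves 3.

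Finally let $K_r(x,\cdot)=K(x,\cdot)*\varphi_r$. By (5), $\|K-K_r\|_{L^1_z}\le C\lambda(r)$ and $\|\nabla_zK_r\|_{L^1_z}\le C\lambda(r)/r$. Write $K=(K-K_r)+K_r$ in $\int K\otimes\nabla f$ and integrate the second term by parts. This proves 4. ∎

**Lemma 5.** *Consider a time at which the equations of an admissible motion hold. Suppose $\sigma\le M$ and $W_\infty(\mu,\sigma)\le\delta$, with $N^{-1/d}\le\delta\le\delta_0$. Then $\mu(\overline B(x,r))\le CMr^d$ for all $x$ and all $r\ge\delta$, and*
$$|\dot x_i-b(x_i)-\mathcal K\sigma(x_i)-P_i^{5\delta}|\le CM\lambda(\delta).$$

*Proof.* The first claim follows from $\mu(\overline B(x,r))\le\sigma(\overline B(x,r+\delta))$.

For the second, let $y$ be coupled to $x_j$, with $|y-x_j|\le\delta$. If $|x_j-x_i|>5\delta$, then $|y-x_i|>4\delta$ and
$$|k_{ij}-K(x_i,y-x_i)|\le O_{2\delta}(x_i,y-x_i).$$
Otherwise $|y-x_i|\le6\delta$. Integrate against the coupling and use (4). ∎

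For soft kernels, mollification removes the logarithm from this estimate.

**Lemma 6.** *Suppose the kernel is critical and soft.*

1. *Under the hypotheses of Lemma 5, $|\dot x_i-b(x_i)-\mathcal K(\varphi_\delta*\mu)(x_i)-P_i^{4\delta}|\le CM\delta$.*
2. *$\|\mathcal Kf\|_{L^2}\le C\|f\|_{H^{-1}}$ for $f\in L^2$.*

*Proof.* 1. We have $\mathcal K(\varphi_\delta*\mu)(x_i)=\frac1N\sum_jK_\delta(x_i,x_j-x_i)$ and $|K_\delta|\le C/\delta$. The terms with $|x_j-x_i|\le4\delta$ therefore contribute at most $CM\delta$.

Write $K=g(|z|)H(x,z)$, so that $|\nabla_z^2H|\le C|z|^{-3}$. Since $\varphi$ is even, for $r=|x_j-x_i|>4\delta$ we get
$$|k_{ij}-K_\delta(x_i,x_j-x_i)|\le C\delta^2r^{-3}+Cr^{-1}V_g[r-\delta,r+\delta].$$
Using the coupling with $\sigma$, these terms contribute at most
$$CM\int_{3\delta}^\infty\big(\delta^2s^{-3}+s^{-1}V_g[s-2\delta,s+2\delta]\big)s\,ds\le CM\delta.$$

2. With $\omega=(\cos\vartheta,\sin\vartheta)$, expand $A(x,\omega)\omega=\sum_nA_n(x)e^{in\vartheta}$. Then $\|A_n\|_\infty\le C/(1+n^2)$. The Fourier transform of $g(r)r^{-1}e^{in\vartheta}$ has modulus
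$$2\pi\Big|\int_0^Rg(r)J_n(r|\xi|)\,dr\Big|,$$
where $J_n$ is the Bessel function.

The primitives of $J_0$ and $J_1$ are bounded. The identities $J_{n+1}=J_{n-1}-2J_n'$ and $\sum_nJ_n^2=1$ then give $|\int_0^sJ_n|\le C(1+|n|^{1/2})$ for all $s$. Integrating by parts against $dg$, and using $|J_n|\le1$ when $|\xi|\le1$, we bound the Fourier transform by $C(1+|n|^{1/2})/(1+|\xi|)$. Apply Plancherel's theorem and sum over $n$. ∎

## 3. Proof of Theorem 2

We use standard facts about a bounded continuous vector field with spatial modulus $C\lambda$. By Osgood's lemma it has a unique flow of homeomorphisms, which is stable under locally uniform convergence of such fields. By mollification, the flow increases the supremum of a density by a factor of at most $\exp\int\|(\operatorname{div}u)_-\|_\infty\,dt$.

**Existence.** Let $M=2\|\rho_0\|_\infty$. For densities bounded by $M$, Lemma 4 gives $\|u\|_\infty+\|\operatorname{div}u\|_\infty\le U:=C(1+M)$. Put $\tau=(\log2)/U$.

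Let $\mathcal X$ be the set of curves of probability densities on $[0,\tau]$ that start at $\rho_0$, are bounded by $M$, are supported within distance $1$ of $\operatorname{supp}\rho_0$, and are $U$-Lipschitz in $W_1$. This set is convex, and compact for uniform $W_1$ convergence.

Send $\rho\in\mathcal X$ to the curve $\tilde\rho$ obtained by transporting $\rho_0$ with $b+\mathcal K\rho$. This maps $\mathcal X$ to itself. The map is continuous, because $K(x,\cdot)\in L^1$ and Lemma 4(1) make the velocity fields converge locally uniformly. Schauder's theorem gives a solution. As $\tau$ depends only on $\|\rho_0\|_\infty$, we also get the continuation criterion.

**Uniqueness.** For two solutions, $\delta(t)=\|Y_t-Y_t'\|_\infty$ satisfies $\delta(t)\le C\int_0^t\lambda(\delta(s))\,ds$ by Lemma 4(1,2). Hence $\delta=0$.

**Regularity.** Add to $\mathcal X$ the closed convex constraint $\operatorname{Lip}\rho_t\le q(t)$. Lemma 4(4), with $r=1/(1+q)$, gives $\operatorname{Lip}u_t\le\Lambda(t):=C\log(e+q(t))$. We have
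$$\tilde\rho_t(x)=\rho_0(Y_{t,0}x)\exp\Big(-\int_0^t\operatorname{div}u_s(Y_{t,s}x)\,ds\Big).$$
By Lemma 4(3),
$$\operatorname{Lip}\tilde\rho_t\le2e^{\int_0^t\Lambda}\operatorname{Lip}\rho_0+C\int_0^te^{\int_s^t\Lambda}(1+q(s))\,ds.$$
The right side equals $q(t)$ if $q'=\Lambda q+C(1+q)$ and $q(0)=2\operatorname{Lip}\rho_0$. This ODE has a global solution, so the constraint is preserved on all of $[0,\tau]$. Iterating gives spatial Lipschitz bounds for as long as $\rho$ is bounded. Lipschitz continuity in time follows from (1).

**Global existence.** Put $M(t)=\|\rho_t\|_\infty$. For almost every $t$ we have $M'=-M\operatorname{div}u$ at a maximum point of $\rho_t$. We evaluate (6) at such a point.

In case 1, $dG$ is nonpositive with total mass $-G(0+)$, so $\operatorname{div}\mathcal K\rho\ge0$ there. In case 2,
$$\operatorname{div}\mathcal K\rho\ge cM-C\int\frac{\rho(x+z)}{|z|}\,dz\ge cM-C\sqrt M.$$
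In case 3, $dG\ge-Cr^{d-1}dr$, so $\operatorname{div}\mathcal K\rho\ge-C$. In every case $M'\le CM$. ∎

## 4. The short-range force

The force $P_i^\varepsilon$ can be arbitrarily large, however close $\mu$ is to a bounded density. This section bounds its effect.

### 4.1 A differential inequality for $W_\infty$

We use Hall's condition in the form given by Strassen [St]. For $\mu=\frac1N\sum_i\delta_{x_i}$ and a probability measure $\sigma$,

$$W_\infty(\mu,\sigma)\le r\iff\sigma\Big(\bigcup_{i\in S}\overline B(x_i,r)\Big)\ge\frac{|S|}N\quad\text{for all }S\subset\{1,\dots,N\}. \tag{7}$$

**Proposition 7.** *Consider an admissible motion in the critical case. Let $w$ be a bounded continuous vector field with spatial modulus a multiple of $\lambda$. Let $\sigma_t\le M$ be compactly supported probability densities transported by $w$.*

*Then $\eta(t)=W_\infty(\mu_t,\sigma_t)$ is absolutely continuous, and the following holds for almost every $t$. If $\eta\le\varepsilon<r_0$ and*
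$$|\dot x_i-P_i^\varepsilon-w(t,y)|\le E\qquad\text{for all $i$ and all }y\in\overline B(x_i,\eta),$$
*then, with an absolute constant $C$,*
$$\eta'\le E+CM\big(\varepsilon+\eta\log(e+MN\varepsilon^2)\big).$$

*Proof.* Absolute continuity follows from
$$|\eta(t)-\eta(s)|\le\max_i|x_i(t)-x_i(s)|+\|w\|_\infty|t-s|.$$
Fix a time $t$ at which $\eta$ and all $x_i$ are differentiable and the equations of motion hold. Quantities without a time argument are evaluated at $t$. Note that $\eta>0$, since $\sigma_t$ has a density. We may assume $\eta'>0$, and we bound an arbitrary $V$ with $0<V<\eta'$.

Write $U_S(s,r)=\bigcup_{i\in S}\overline B(x_i(s),r)$, and let $Z_h$ be the flow of $w$ from $t$ to $t+h$.

*Step 1: a tight set.* For small $h>0$ we have $\eta(t+h)>\eta+Vh$. By (7), there are a fixed nonempty set $S$ and a sequence $h\downarrow0$ along which

$$\sigma_{t+h}\big(U_S(t+h,\eta+Vh)\big)<|S|/N. \tag{8}$$

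For any $r<\eta$ and small $h$, the map $Z_h$ sends $U_S(t,r)$ into the set in (8). Thus $\sigma_t(U_S(t,r))\le|S|/N$. Let $r\uparrow\eta$. Since circles are $\sigma_t$-null, this and (7) give

$$\sigma_t(U_S(t,\eta))=|S|/N. \tag{9}$$

*Step 2: an escaping point.* By (8) and (9), there are points $y_h\in U_S(t,\eta)$ with $Z_hy_h\notin U_S(t+h,\eta+Vh)$. Along a subsequence, $y_h\to y$ and $|y_h-x_i|\le\eta$ for a fixed $i\in S$. In the limit,
$$|y-x_j|\ge\eta\quad\text{for all }j\in S,\qquad|y-x_i|=\eta.$$
Put $\nu=(y-x_i)/\eta$. Then
$$\eta+Vh<|Z_hy_h-x_i(t+h)|\le\eta+h\,(w(t,y)-\dot x_i)\cdot\nu+o(h).$$
With $r_j=|x_j-x_i|$, it follows from (3) that

$$V\le E+\frac1N\sum_{0<r_j\le\varepsilon}\frac{((x_j-x_i)\cdot\nu)_+}{r_j^2}. \tag{10}$$

*Step 3: agents in $S$.* For $j\in S$, the inequality $|x_j-y|^2\ge\eta^2$ says that $(x_j-x_i)\cdot\nu\le r_j^2/(2\eta)$. The corresponding term of (10) is therefore at most $1/\max(\eta,r_j)$. Moreover $\mu_t(\overline B(x_i,r))\le4\pi Mr^2$ for $r\ge\eta$. Summing over dyadic annuli, the agents in $S$ contribute at most $CM\varepsilon$.

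*Step 4: agents outside $S$.* Let $s_1\le\dots\le s_n$ be the distances $r_j\le\varepsilon$ with $j\notin S$. Let $S_k$ be the set of the first $k$ of these agents. Apply (7) to $S\cup S_k$ and subtract (9):
$$\frac kN\le\sigma_t\big(U_{S_k}(t,\eta)\setminus U_S(t,\eta)\big)\le M\,\big|\overline B(x_i,\eta+s_k)\setminus\overline B(x_i,\eta)\big|=\pi M(2\eta s_k+s_k^2).$$
Hence $s_k>0$, $n\le3\pi MN\varepsilon^2$, and
$$\frac1{Ns_k}\le\frac{4\pi M\eta}k+\sqrt{\frac{2\pi M}{Nk}}.$$
Summing over $k\le n$, these agents contribute at most $CM(\eta\log(e+MN\varepsilon^2)+\varepsilon)$ to (10). Let $V\uparrow\eta'$. ∎

### 4.2 Individual displacements

For a unit vector $\nu$, (3) implies

$$\nu\cdot k_{ij}\le\begin{cases}(\nu\cdot(x_i-x_j))^{-\alpha}&\text{if }\nu\cdot(x_i-x_j)>0,\\0&\text{otherwise.}\end{cases} \tag{11}$$

This reduces the motion of a cluster to a one-dimensional inequality.

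**Lemma 8.** *Let $\xi_1,\dots,\xi_n$ be absolutely continuous real functions on an interval of length at most $\tau$. Suppose that almost everywhere*
$$\dot\xi_i\le\frac1N\sum_{j:\,\xi_j<\xi_i}(\xi_i-\xi_j)^{-\alpha}.$$
*Then $\xi_i(t)-\xi_i(s)\le2n^2(\tau/N)^{1/(1+\alpha)}$ for $s\le t$.*

*Proof.* Put $h=(\tau/N)^{1/(1+\alpha)}$. Let $q_1\le\dots\le q_n$ be the ordered values, and let $F_k=\max_{l\le k}(q_l-lh)$. These functions are absolutely continuous.

For almost every time, $F_k'=q_l'=\dot\xi_i$ for a maximising index $l$ and some $i$ with $\xi_i=q_l$. Maximality gives $q_l-q_j\ge h$ for all $j<l$. Hence $F_k'\le nh^{-\alpha}/N=nh/\tau$. For $s\le t$ we obtain
$$q_k(t)\le F_k(t)+kh\le F_k(s)+nh+kh\le q_k(s)+2nh.$$

If some $\xi_i$ increased by more than $2n^2h$, there would be times $t_0<\dots<t_n$ with each successive increment larger than $2nh$. At two of these times, $\xi_i$ equals $q_k$ for the same $k$. This contradicts the last display. ∎

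**Lemma 9.** *Let $I$ be an interval of length at most $\tau$ starting at $t_0$, and let $\varepsilon<r_0$. Let $v(t,x)$ be continuous and $\Lambda$-Lipschitz in $x$. Suppose that on $I$ every closed ball of radius $\varepsilon$ contains at most $n$ agents, and that $|\dot x_i-v(t,x_i)-P_i^\varepsilon|\le E$ almost everywhere for all $i$. Put*
$$V=2\Lambda\varepsilon+E+\frac nN\Big(\frac{2n}\varepsilon\Big)^\alpha,\qquad Q=\tau V+2n^2\Big(\frac\tau N\Big)^{1/(1+\alpha)}.$$
*If $Q<\varepsilon/(8n)$, then for all $i$ and all $t\in I$,*

$$\Big|x_i(t)-x_i(t_0)-\int_{t_0}^tv(s,x_i(s))\,ds\Big|\le Q. \tag{12}$$

*Proof.* At time $t_0$, link two agents if their distance is at most $\varepsilon/n$, and call the connected components clusters. A connected set of $n+1$ agents would lie in a ball of radius $\varepsilon$. So each cluster has at most $n$ agents and diameter at most $\varepsilon$.

Work on the largest initial subinterval on which the left side of (12) is at most $\varepsilon/(8n)$ for every $i$. The hypothesis on $Q$ gives $\Lambda\tau\le1/16$. For $z=x_j-x_k$, the number $S=\sup|z(t)-z(t_0)|$ therefore satisfies $S\le\frac\varepsilon{4n}+\frac1{16}(|z(t_0)|+S)$. That is,
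$$S\le\frac{4\varepsilon}{15n}+\frac{|z(t_0)|}{15}.$$
So agents in different clusters stay at least $\varepsilon/(2n)$ apart, and agents in the same cluster stay within $2\varepsilon$.

Fix $i$ and a unit vector $\nu$. For $j$ in the cluster of $i$, set
$$\xi_j(t)=\nu\cdot\Big(x_j(t)-\int_{t_0}^tv(s,x_i(s))\,ds\Big)-V(t-t_0).$$
The three terms of $V$ absorb, respectively, $v(t,x_j)-v(t,x_i)$, the error $E$, and the part of $P_j^\varepsilon$ due to other clusters. By (11), Lemma 8 applies to the $\xi_j$. As $\nu$ is arbitrary, (12) holds on the subinterval. Since $Q<\varepsilon/(8n)$, the subinterval is all of $I$. ∎

**Corollary 10.** *In the critical case, suppose the hypotheses of Lemma 9 on $v$, $n$ and $E$ hold on $[0,T]$. Suppose that, for some $\Xi\ge1$, we have $1\le\sqrt N\varepsilon\le\Xi$ and $n,\ \Lambda,\ \sqrt NE\le\Xi$. Then*
$$\sup_{t\le T}\Big|x_i(t)-x_i(0)-\int_0^tv(s,x_i(s))\,ds\Big|\le C(1+T)\,\Xi^5N^{-1/2}.$$

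*Proof.* Take $\tau=(60\,\Xi^3)^{-2}$. Then $\sqrt NQ\le7\,\Xi^2\sqrt\tau<1/(8\Xi)$, so Lemma 9 applies. Sum (12) over at most $1+T/\tau$ intervals. ∎

### 4.3 Proof of Proposition 3

For $\kappa\le N^{-1/d}$, multiply $\overline K$ by $\min(1,|z|/\kappa)^{\alpha+1}$, and give it the value $\{0\}$ at $z=0$. This set-valued map is bounded and upper semicontinuous, with nonempty compact convex values. The corresponding inclusion therefore has global solutions, and its solution set is closed under uniform limits [AC, Chapters 1–2]. These solutions are admissible.

Lemma 8, applied to $\xi_j=\nu\cdot x_j-Ct$, gives uniformly in $\kappa$
$$|x_i(t)-x_i(s)|\le C|t-s|+2N^2(|t-s|/N)^{1/(1+\alpha)}.$$
So a subsequence converges locally uniformly as $\kappa\to0$. On a compact interval where the limit has no collision, the cutoff is eventually inactive. The limit therefore solves the uncut inclusion there.

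Now assume the extra condition, and suppose there is a first collision time. Let $D(t)$ be the diameter of the group of all agents that meet at one given collision point. Shortly before the collision, the forces from outside the group are bounded. For a pair $i,j$ realising $D$, every force from inside the group contributes nonnegatively to $\frac d{dt}|x_i-x_j|$, and $c_{ij}+c_{ji}\ge c^2$. Hence $D'\ge c^2N^{-1}D^{-\alpha}-C$ almost everywhere. This prevents $D\to0$. ∎

## 5. The planar Coulomb force

**Theorem 11.** *Let the kernel be critical and soft, let $\rho$ be a Lipschitz solution on $[0,T]$, and fix a ball containing the initial positions. There are $c,C,N_0>0$ with the following property. Suppose $N\ge N_0$ and*
$$N^{-1/2}\le\ell\le N^{-1/2+c},\qquad(\log N)^{-1/2}\le\theta\le c,\qquad\|\varphi_\ell*\mu_0-\rho_0\|_\infty\le\theta.$$
*Then, with $\Theta=\ell N^{1/2+\theta}$, every motion satisfies*
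$$\frac1N\sum_iD_i(T)\le C\|\varphi_\ell*\mu_0-\rho_0\|_{H^{-1}}+N^{-1/2}\Theta^C.$$

No separation of the agents is assumed, and initial positions may coincide.

*Proof.* **Step 1: an auxiliary density.** For a constant $B\ge1$ chosen below, define
$$L(t)=e^{Bt}\log\Theta,\qquad\bar\eta(t)=N^{-1/2}e^{L(t)},\qquad\varepsilon(t)=\bar\eta(t)/\theta.$$
Then

$$L\ge\theta\log N\ge1/\theta,\qquad\bar\eta'=BL\bar\eta. \tag{13}$$

We require $c\le e^{-BT}/8$. Since $\Theta\le N^{2c}$, this gives $\bar\eta\le N^{-1/4}$. Hence $\varepsilon\le\min(\theta,\delta_0)$ on $[0,T]$ for large $N$.

Set
$$m_t=\varphi_{\varepsilon(t)}*\mu_t,\qquad w=b+\mathcal Km_t.$$
Let $\sigma_t$ be the transport of $\sigma_0=\varphi_\ell*\mu_0$ by $w$. For fixed $N$, both $w$ and $\operatorname{div}w$ are continuous, and Lipschitz in space. So $\sigma$ is continuous in $(t,x)$, Lipschitz in $x$, and compactly supported.

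Put $\eta=W_\infty(\mu_t,\sigma_t)$ and $f=\sigma-\rho$. Initially $\eta\le\ell<\bar\eta$ and $\|f_0\|_\infty\le\theta<1$. Let $[0,T^*]\subset[0,T]$ be the largest interval on which

$$\eta\le\bar\eta,\qquad\|f_t\|_\infty\le1. \tag{14}$$

On this interval $\sigma\le M:=1+\sup\rho$. The constants in Steps 2 and 3 do not depend on $B$ or $c$.

**Step 2: the density and the Lipschitz constant.** The coupling of $\mu$ and $\sigma$ gives
$$\|\varphi_\varepsilon*(\mu-\sigma)\|_\infty\le C\varepsilon^{-3}\eta\,\sup_x\sigma(B(x,2\varepsilon))\le C\eta/\varepsilon\le C\theta.$$
Also $\|\varphi_\varepsilon*\rho-\rho\|_\infty\le C\varepsilon\le C\theta$. Therefore $\|m-\rho\|_\infty\le\|f\|_\infty+C\theta$. In particular $m$, $w$ and $\operatorname{div}w$ are uniformly bounded.

Almost everywhere,
$$\partial_tf+w\cdot\nabla f=-f\operatorname{div}w-\rho\operatorname{div}\mathcal K(m-\rho)-\nabla\rho\cdot\mathcal K(m-\rho).$$
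By Lemma 4(1,3), the right side is bounded by $C(\|f\|_\infty+\theta)$. Integrating along characteristics and using Gronwall's lemma gives

$$\|f_t\|_\infty+\|m_t-\rho_t\|_\infty\le C_1\theta. \tag{15}$$

The field $u$ is Lipschitz by Lemma 4(4). The mass bound in Lemma 5 gives $\operatorname{Lip}(m-\rho)\le C/\varepsilon\le C\sqrt N$. Applying Lemma 4(4) to $m-\rho$ with $r=1/N$, we obtain

$$\operatorname{Lip}w\le C\theta\log N. \tag{16}$$

**Step 3: closing the estimate.** By Lemma 6(1) with $\delta=\varepsilon$, and by (16),
$$|\dot x_i-P_i^{4\varepsilon}-w(t,y)|\le C\varepsilon+C\eta\,\theta\log N\qquad\text{if }|y-x_i|\le\eta.$$
Proposition 7 and (13) now give, almost everywhere on $[0,T^*]$,
$$\eta'\le C\bar\eta\Big(\frac1\theta+\theta\log N+\log(e+16MN\varepsilon^2)\Big)\le C_2L\bar\eta.$$
Choose $B=\max(1,C_2)$, and then $c\le\min\{e^{-BT}/8,\ 1/(2C_1)\}$. Then $\eta-\bar\eta$ is nonincreasing, and $\|f\|_\infty\le1/2$ by (15). Both inequalities in (14) are strict at $T^*$, so $T^*=T$.

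From now on constants may depend on $B$. Since $\Theta\ge e^{\sqrt{\log N}}$, powers of $\Theta$ absorb constants and powers of $\log N$. Put $\delta=\varepsilon(T)\le N^{-1/2}\Theta^C$. As $W_\infty(m,\sigma)\le2\delta$, Lemma 4(2) gives

$$\|\mathcal K(m-\sigma)\|_\infty\le N^{-1/2}\Theta^C. \tag{17}$$

**Step 4: the velocity error.** All the measures involved are supported in a fixed ball, so (17) also holds in $L^2$. By Lemma 6(2),

$$\|w-u\|_{L^2}\le C\|f\|_{H^{-1}}+N^{-1/2}\Theta^C. \tag{18}$$

We have $\partial_tf+\operatorname{div}(uf)=-\operatorname{div}(\sigma(w-u))$. For $\zeta\in C_c^\infty$, test this equation with $\zeta_s=\zeta\circ Y_{s,t}$:
$$\int\zeta f_t=\int\zeta_0f_0+\int_0^t\!\!\int\sigma_s\,(w_s-u_s)\cdot\nabla\zeta_s\,dx\,ds.$$
The maps $Y_{s,t}$ are uniformly bi-Lipschitz, so $\|\zeta_s\|_{H^1}\le C\|\zeta\|_{H^1}$. Hence
$$\|f_t\|_{H^{-1}}\le C\|f_0\|_{H^{-1}}+C\int_0^t\|w_s-u_s\|_{L^2}\,ds.$$
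Together with (18) and Gronwall's lemma, this gives

$$\sup_{t\le T}\|w_t-u_t\|_{L^2}\le C\|f_0\|_{H^{-1}}+N^{-1/2}\Theta^C. \tag{19}$$

**Step 5: trajectories.** By Lemma 5, (16) and (17), Corollary 10 applies with $v=w$, radius $5\delta$ and $\Xi=\Theta^C$. Since $u$ is Lipschitz, Gronwall's lemma yields
$$D_i(T)\le N^{-1/2}\Theta^C+C\int_0^T|w-u|(t,x_i(t))\,dt.$$
Finally,
$$\int|w-u|\,d\mu_t\le\int|w-u|\,\sigma_t\,dx+\eta\operatorname{Lip}(w-u)\le\sqrt M\,\|w-u\|_{L^2}+C\eta\log N.$$
Average over $i$ and use (19). ∎

## 6. Sharp cones and bounded densities

**Theorem 12.** *Let $\rho$ be a solution on $[0,T]$, and fix $M_0$. Let $\sigma_0\le M_0$ be a compactly supported probability density, and put $\sigma_t=(Y_t)_\#\sigma_0$. Define*
$$\eta_0=N^{-1/d}+W_\infty(\mu_0,\sigma_0)+\sup_{t\le T}\|\mathcal K(\sigma_t-\rho_t)\|_\infty.$$
*There are $\gamma=\gamma(d,\alpha)>0$ and constants $C,T_0,N_0>0$, independent of $\sigma_0$, with the following property. If $N\ge N_0$ and $\eta_0\le N^{-1/d+\gamma}$, then every motion satisfies*

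- *$\max_iD_i(T)\le C\eta_0$ in the subcritical case;*
- *$\max_iD_i(T_0)\le N^{-1/4}$ in the critical case.*

The choice $\sigma_0=\rho_0$ gives simply $\eta_0=N^{-1/d}+W_\infty(\mu_0,\rho_0)$.

*Proof.* Since $\operatorname{div}u$ is bounded, $\sigma_t\le M$ for a fixed $M$.

**Subcritical case.** The field $u$ is $\Lambda$-Lipschitz by Lemma 4(1). Put
$$\gamma=\frac1{13d}\Big(\frac1{1+\alpha}-\frac1d\Big)>0,\qquad n=\lceil N^{3d\gamma}\rceil,\qquad\tau=n^{-2}.$$
Then

$$n^4N^{-1/(1+\alpha)}=o(N^{-1/d}). \tag{20}$$

Let $\delta(t)=\eta_0e^{Bt}$, with $B\ge\Lambda$ chosen below. For large $N$ we have $\delta(T+1)\le N^{-1/d+2\gamma}\le\delta_0/2$. Let $[0,T^*]$ be the largest interval on which $\max_iD_i(t)\le\delta(t)$. On this interval $W_\infty(\mu_t,\sigma_t)\le2\delta(t)$.

Consider $[k\tau,(k+1)\tau]\cap[0,T^*]$, and put $\delta_k=\delta((k+1)\tau)$ and $\varepsilon=10\delta_k$. By Lemma 5, a ball of radius $\varepsilon$ contains at most $CN^{2d\gamma}\le n$ agents, and
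$$|\dot x_i-u(t,x_i)-P_i^\varepsilon|\le C\delta_k.$$
By (20), for large $N$,
$$\frac nN\Big(\frac{2n}\varepsilon\Big)^\alpha\le\varepsilon\Big(\frac{2nN^{-1/(1+\alpha)}}\varepsilon\Big)^{1+\alpha}\le\varepsilon,\qquad2n^2\Big(\frac\tau N\Big)^{1/(1+\alpha)}\le2\tau n^4N^{-1/(1+\alpha)}\le\tau\delta_k.$$
So in Lemma 9 we have $Q\le C\tau\delta_k<\varepsilon/(8n)$, with $C$ independent of $B$.

For large $N$ we also have $\sum_{k\tau\le t}\tau\delta_k\le\delta(t+2\tau)/B\le2\delta(t)/B$. Summing (12) and applying Gronwall's lemma gives
$$\max_iD_i(t)\le2Ce^{\Lambda T}\delta(t)/B\qquad(t\le T^*).$$
Choose $B\ge4Ce^{\Lambda T}$. The right side is then at most $\delta(t)/2$, so $T^*=T$.

**Critical case.** Take $\gamma=1/200$, $\delta(t)=2\eta_0N^{Bt}$ and $T_0\le\min(T,\gamma/B)$. Then $\delta(t)\le2N^{-1/2+2\gamma}$ on $[0,T_0]$.

As long as $\eta=W_\infty(\mu_t,\sigma_t)\le\delta(t)$, Lemmas 4(1) and 5 allow us to apply Proposition 7 with $w=u$, $\varepsilon=5\delta$ and $E=C\lambda(\delta)$. This gives $\eta'\le C_1\delta\log N$. Choose $B=C_1$. Then $\eta-\delta$ is nonincreasing, so $\eta<\delta$ throughout $[0,T_0]$.

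Let $\delta_*=\delta(T_0)$ and $v=\varphi_{\delta_*}*u$. Then $\|v-u\|_\infty\le C\lambda(\delta_*)$ and $\operatorname{Lip}v\le C_2\log N$. By Lemma 5, Corollary 10 applies with radius $5\delta_*$ and $\Xi=N^{5\gamma}$. Gronwall's lemma gives
$$\max_iD_i(T_0)\le CN^{-1/2+25\gamma+C_2T_0}.$$
If also $C_2T_0\le1/16$, this is at most $N^{-1/4}$ for large $N$. ∎

## 7. Proof of Theorem 1

Take
$$\ell=N^{-1/d}(\log N)^{3/d},\qquad\theta=(\log N)^{-1/2},\qquad\sigma_0=\varphi_\ell*\mu_0,\qquad\bar\sigma_0=\varphi_\ell*\rho_0.$$
Call an event *likely* if it fails with probability at most $Ce^{-c(\log N)^2}$. An intersection of polynomially many such events, with uniform constants, is likely. We may assume that $N$ is large.

The value $\sigma_0(x)$ is an average of independent variables whose size and variance are at most $C\ell^{-d}$. Since $N\ell^d\theta^2=(\log N)^2$, Bernstein's inequality shows that $|\sigma_0(x)-\bar\sigma_0(x)|\le\theta/4$ is likely. Both functions are $C\ell^{-d-1}$-Lipschitz and supported in a fixed ball. A union bound over a grid of polynomial size shows that

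$$\|\sigma_0-\bar\sigma_0\|_\infty\le\theta/2 \tag{21}$$

is likely.

**Part (a).** By Theorem 2, $\rho$ is Lipschitz. Since $\|\bar\sigma_0-\rho_0\|_\infty\le C\ell$, (21) gives the hypothesis of Theorem 11.

We have $\|\varphi_\ell\|_{H^{-1}}^2\le C\log N$. By independence,
$$\mathbb E\|\sigma_0-\bar\sigma_0\|_{H^{-1}}^2\le C(\log N)/N.$$
Changing one initial position changes $\|\sigma_0-\bar\sigma_0\|_{H^{-1}}$ by at most $C\sqrt{\log N}/N$. The bounded differences inequality therefore shows that $\|\sigma_0-\rho_0\|_{H^{-1}}\le C\ell$ is likely. Since $\Theta=(\log N)^{3/2}e^{\sqrt{\log N}}$, Theorem 11 gives (a).

**Parts (b) and (c).** On the event (21), $\sigma_0\le M_0:=\|\rho_0\|_\infty+1$. Let $\sigma_t$ and $\bar\sigma_t$ be the images of $\sigma_0$ and $\bar\sigma_0$ under $Y_t$. Fix $(t,x)$ and put $h(y)=K(x,Y_ty-x)$. Then
$$\mathcal K\sigma_t(x)=\frac1N\sum_i(\varphi_\ell*h)(x_i(0)),\qquad\mathbb E\,\mathcal K\sigma_t(x)=\mathcal K\bar\sigma_t(x).$$

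Split $h=h_1+h_2$, where $h_1$ is the part on $\{|Y_ty-x|\le\ell\}$. We have $|K(x,z)|\le C|z|^{1-d}\mathbf 1_{|z|\le R}$, and the image of Lebesgue measure under $Y_t$ has bounded density. Therefore
$$\|h_1\|_1\le C\ell,\qquad\|h_2\|_\infty\le C\ell^{1-d},\qquad\|h_2\|_2^2\le C\ell^{2-d}\log N.$$
The summands thus have size at most $C\ell^{1-d}$ and variance at most $C\ell^{2-d}\log N$. By Bernstein's inequality, $|\mathcal K(\sigma_t-\bar\sigma_t)(x)|\le\ell$ is likely.

On the event (21), both fields have modulus $C\lambda$ in $(t,x)$ by Lemma 4(1,2), and they vanish outside a fixed ball. Another grid argument shows that
$$\sup_{t\le T}\|\mathcal K(\sigma_t-\bar\sigma_t)\|_\infty\le C\ell$$
is likely. Moreover $W_\infty(\mu_0,\sigma_0)\le\ell$ and $W_\infty(\bar\sigma_0,\rho_0)\le\ell$.

In the subcritical case $Y_t$ is Lipschitz, so Lemma 4(2) gives $\|\mathcal K(\bar\sigma_t-\rho_t)\|_\infty\le C\ell$. Hence $\eta_0\le C\ell$, and Theorem 12 gives (b).

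In the critical case $u$ is log-Lipschitz, so $W_\infty(\bar\sigma_t,\rho_t)\le C\ell^{\exp(-Ct)}$. On a sufficiently short interval, independent of $N$, Lemma 4(2) then gives $\eta_0\le N^{-1/2+\gamma}$. Theorem 12, applied on that interval, gives (c). ∎

## 8. Why a quantitative hypothesis is needed

For the reciprocal repulsive Coulomb flow, convergence of the initial measures and of their energies suffices for the mean-field limit [S]. The following periodic example shows that, without reciprocity, these conditions do not determine the velocities of the agents.

Work on $\mathbb R^2/\mathbb Z^2$ with $\alpha=1$, $b=0$ and $R<1/2$. Take $g$ Lipschitz with $g(0+)=1$, and a soft profile $A(\omega)$ with $A(e_1)\ne A(-e_1)$. The uniform density is stationary, with velocity $\bar u=\int K$.

Place $N=nm$ agents on the lattice $\{(i/n,j/m)\}$, where $m=\lfloor\log n\rfloor$. Every agent sees the same configuration, so the lattice translates rigidly, with velocity $V_N=\frac1N\sum_{z\ne0}K(z)$. An agent's own row contributes
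$$\big(A(-e_1)-A(e_1)\big)e_1\cdot\frac1m\sum_{i\ge1}\frac{g(i/n)}i\ \longrightarrow\ \big(A(-e_1)-A(e_1)\big)e_1.$$
For $z$ in another row, every $z'$ in the lattice cell centred at $z$ satisfies $|K(z)|\le2/|z'|$. By dominated convergence, the other rows contribute $\bar u+o(1)$. Thus
$$V_N\to\bar u+\big(A(-e_1)-A(e_1)\big)e_1\ne\bar u.$$

The initial measures nevertheless converge to the uniform density in $W_\infty$. Their logarithmic energies also converge: the own row contributes $O(1/m)$, and dominated convergence applies to the others. So every agent travels at the wrong limiting velocity, although both the measures and the energies converge.
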